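\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Robust width without randomness:\\ Compressed sensing from explicit Pauli measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n\times n$ matrix of rank $r$ can be reconstructed by nuclear norm minimization from $rn\operatorname{polylog}(n)$ of its Pauli coefficients, provided these are selected at random.
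In this paper, we select them deterministically.
We construct an explicit list of $rn^{1+o(1)}$ Pauli observables which satisfies the robust width property of Cahill and Mixon, and which therefore gives stable and robust reconstruction of all nearly rank-$r$ matrices at once.
This is optimal up to the factor $n^{o(1)}$ for every rank.
For each fixed $\gamma>0$, a list of size $r^{1+\gamma}n^{1+o(1)}$ attains the dimension-free error bound known for random lists.
Our observables can be measured in $rn^{o(1)}$ stabilizer bases, which leads to a tomography scheme with fixed settings that is almost optimal in both the number of settings and the number of copies of the state.
We also obtain explicit frames of redundancy $n^{o(1)}$ for which PhaseLift is stable with absolute constants.
\end{abstract}

\section{Introduction}

Let $X^\natural$ be an unknown complex $n\times n$ matrix, where $n=2^\ell$ and $\ell\geq2$.
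Suppose we can only examine $X^\natural$ through its inner products with \textit{Pauli matrices}, that is, the $n^2$ tensor products of $\ell$ factors taken from
\[
I=\begin{bmatrix}1&0\\0&1\end{bmatrix},\qquad
\sigma_x=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad
\sigma_y=\begin{bmatrix}0&-\mathrm{i}\\\mathrm{i}&0\end{bmatrix},\qquad
\sigma_z=\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
\]
This is the situation in quantum state tomography, where $X^\natural$ describes $\ell$ qubits.
A list $W_1,\ldots,W_m$ of Pauli matrices determines the sensing operator
\begin{equation}
\label{eq.Phi}
\Phi X:=\sqrt{\frac nm}\,\big(\Tr[W_iX]\big)_{i=1}^m,
\end{equation}
which is scaled so that the complete list gives an isometry.
From data $y=\Phi X^\natural+e$ with $\|e\|_2\leq\epsilon$, one computes
\[
X^\star\quad\in\quad\arg\min\quad\|X\|_*\quad\mbox{subject to}\quad\|\Phi X-y\|_2\leq\epsilon.
\]
Here and below, $\|\cdot\|_*$, $\|\cdot\|_2$ and $\|\cdot\|_\op$ are the nuclear, Frobenius and operator norms, and $X_r$ is a best approximation of $X$ of rank at most $r$.
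The goal is a short list for which
\begin{equation}
\label{eq.guarantee}
\|X^\star-X^\natural\|_2\leq\frac{C_0}{\sqrt r}\|X^\natural-X^\natural_r\|_*+C_1\epsilon
\qquad
\forall X^\natural\in\C^{n\times n},\ \epsilon\geq0,\ \|e\|_2\leq\epsilon.
\end{equation}
Such a $\Phi$ is injective on the matrices supported in the first $r$ columns, and so $m\geq rn$.
Gross, Liu, Flammia, Becker and Eisert~\cite{GrossEtal} proposed drawing the list at random, and Liu~\cite{Liu} showed that $O(rn\log^6n)$ random Pauli matrices give a uniform guarantee with absolute constants.
These results do not identify any particular list that works, and no efficient test is known for certifying a random one.

In this paper, we construct a list of size
\[
m\leq rn\cdot 2^{O((\log\log n)^3)}=rn^{1+o(1)}
\]
which satisfies \eqref{eq.guarantee} with $C_0=1$ and $C_1=O(\sqrt{\log 2r})$.
Enlarging the list by a factor of $r^\gamma$ makes $C_1$ depend only on $\gamma$.
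Each member of the list is computed from its index in time polynomial in the number of qubits, and the list splits into $m/n$ commuting families, each of which is measured by a single Clifford circuit.

Section~2 reviews earlier work and explains why we aim for robust width instead of restricted isometry.
Section~3 states the main result and reduces it to an estimate for one range of singular values.
In Section~4, we construct a short list of commuting families whose eigenspaces split every low-rank matrix almost evenly, and in Section~5, we use this list to prove the required estimate.
Section~6 gives applications to tomography and phase retrieval, and Section~7 describes what remains open.

\section{Perspective: Random and explicit measurements}

Following Recht, Fazel and Parrilo~\cite{RechtFP}, the usual route to \eqref{eq.guarantee} is the \textit{restricted isometry property}
\begin{equation*}
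\tag{$(r,\delta)$-RIP}
\big|\|\Phi X\|_2^2-\|X\|_2^2\big|\leq\delta\|X\|_2^2
\qquad\forall X\mbox{ such that }\rank(X)\leq r.
\end{equation*}
This is how random Pauli measurements are analyzed in~\cite{FlammiaGLE,Liu}; see~\cite{QinWZ} for a recent survey.
However, explicit restricted isometries are scarce.
For sparse vectors, coherence estimates stop at sparsity $m^{1/2}$.
This exponent was first exceeded in~\cite{BourgainEtal}, and the recent construction of K\"ummerle and Mixon~\cite{KummerleM} reaches $2/3$, whereas random matrices reach $1$.
Our signals have about $rn$ degrees of freedom in a space of dimension $n^2$, and so a quadratic loss would leave no compression at all, even when $r=1$.

Fortunately, RIP is more than we need.
Cahill and Mixon~\cite{CahillM} introduced the \textit{robust width property}, which for the nuclear norm can be written as
\begin{equation*}
\tag{$(\rho,\alpha)$-RWP}
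\|\Phi X\|_2\geq\alpha\|X\|_2
\qquad\forall X\mbox{ such that }\|X\|_2>\rho\|X\|_*,
\end{equation*}
and they showed that it characterizes the guarantee we seek:

\begin{theorem}[Theorem~3 and Section~4.4 in~\cite{CahillM}]
\label{thm.CM}
If $\Phi$ satisfies $(\rho,\alpha)$-RWP with $\rho\leq1/\sqrt{32r}$, then \eqref{eq.guarantee} holds with $C_0=4\rho\sqrt r$ and $C_1=2/\alpha$.
Conversely, \eqref{eq.guarantee} implies $(\rho,\alpha)$-RWP with $\rho=2C_0/\sqrt r$ and $\alpha=1/(2C_1)$.
\end{theorem}

Several deterministic schemes are known when the measurements need not be Pauli matrices.
Forbes and Shpilka~\cite{ForbesS} recover every matrix of rank $r$ from $4rn$ explicit noiseless measurements by an algebraic algorithm, and they single out stability to noise as an important open question.
Kech~\cite{Kech} gives explicit frames of size $O(n)$ for which PhaseLift succeeds, but without dimension-free stability constants.
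Another line of work reduces the randomness by sampling from designs or Clifford orbits~\cite{GrossKK,KuengRT,KuengZG}; there, the final selection is still random.
For Pauli measurements, we know of no explicit list of size $n^{2-c}$ in the literature which has been shown to satisfy \eqref{eq.guarantee}.

Our proof borrows several ideas from pseudorandomness.
Indyk~\cite{Indyk} embedded $\ell_2$ into $\ell_1$ by repeatedly splitting a vector into blocks of nearly equal norm.
Fawzi, Hayden and Sen~\cite{FawziHS} developed this into explicit metric uncertainty relations and quantum identification codes, and theirs is the closest earlier work.
Theorem~\ref{thm.balance} below is a version of their uncertainty relation for subspaces of any dimension in place of single vectors.
It can also be read as a quantum-to-classical extractor against side information of bounded dimension; the explicit extractors of Berta, Fawzi and Wehner~\cite{BertaFW} allow more general side information, but use more than $n$ bases.
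We prove it by adapting the Nisan--Wigderson hybrid argument~\cite{NisanW}, as used in Trevisan's extractor~\cite{DePVR,RazRV,Trevisan}, to the Pauli channels of Ambainis and Smith~\cite{AmbainisS}.
In the commutative setting, Cheraghchi and Indyk~\cite{CheraghchiI} used linear condensers to choose Walsh--Hadamard samples.
Finally, we sample blocks of a matrix along an expander graph, as is done for entries in deterministic matrix completion~\cite{BhojanapalliJ,HeimanSS} and in phase retrieval with polarization~\cite{AlexeevBFM,BandeiraCM}.

\section{Main result}

We first recall some standard facts about Pauli matrices (see Chapter~10 of~\cite{NielsenC}).
They can be indexed as $\{W_g\}_{g\in\F_2^{2\ell}}$ in such a way that $W_0=I$, the product $W_gW_h$ is a unimodular multiple of $W_{g+h}$, and
\[
W_gW_h=(-1)^{[g,h]}W_hW_g,
\]
where $[\cdot,\cdot]$ is the standard symplectic form.
Each $W_g$ is self-adjoint and unitary, and the matrices $W_g/\sqrt n$ form an orthonormal basis for the inner product $\langle X,Y\rangle=\Tr[XY^*]$.
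For a subspace $\Lambda\subseteq\F_2^{2\ell}$ with symplectic complement $\Lambda^\perp$, define
\[
\T_\Lambda X:=\frac1{|\Lambda|}\sum_{g\in\Lambda}W_gXW_g.
\]
Then $\T_\Lambda$ is the orthogonal projection onto $\operatorname{span}\{W_h:h\in\Lambda^\perp\}$, and so $\T_\Lambda\T_\Gamma=\T_{\Lambda+\Gamma}$.

\begin{definition}
A subspace $\Lambda$ is \textit{isotropic} if $\Lambda\subseteq\Lambda^\perp$, and a subspace $L$ is \textit{Lagrangian} if $L=L^\perp$.
The \textit{stabilizer basis} $\B(L)$ of a Lagrangian $L$ is the orthonormal joint eigenbasis of the $n$ commuting matrices $\{W_g\}_{g\in L}$.
The \textit{sensing operator} of a list of Lagrangians $L_1,\ldots,L_M$ is the operator \eqref{eq.Phi} for the $m=Mn$ matrices $W_g$ with $g\in L_i$ and $i\leq M$.
\end{definition}

Our lists may contain repetitions, and $\E$ denotes the average over a list.
Since $\T_L$ projects onto the matrices which are diagonal in $\B(L)$, the sensing operator satisfies
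\begin{equation}
\label{eq.norm}
\|\Phi X\|_2^2
=n\,\E_L\|\T_LX\|_2^2
=n\,\E_L\sum_{\varphi\in\B(L)}|\varphi^*X\varphi|^2.
\end{equation}
Thus our measurements can be viewed either as $Mn$ Pauli coefficients or as $Mn$ rank-one projections.

We call a list of subspaces \textit{explicit} if a deterministic algorithm computes a basis for its $i$th member in time polynomial in $\ell$ and the bit length of the parameters.
Throughout, we write
\[
Q_n:=2^{C(\log_2\log_2n)^3},
\]
where $C$ is an absolute constant which may grow from one occurrence to the next.
In particular, $Q_n=n^{o(1)}$, and $Q_n$ absorbs any fixed power of $\ell$.

\begin{theorem}
\label{thm.main}
For all integers $r\geq1$ and $1\leq J\leq\ell$, there is an explicit list of
\[
M\leq r^{1+1/J}Q_n
\]
Lagrangians whose sensing operator satisfies $(\rho,\alpha)$-RWP with
\[
\rho=\frac1{\sqrt r},\qquad\alpha=\frac1{5\sqrt J}.
\]
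\end{theorem}

Applying this with $32r$ in place of $r$, Theorem~\ref{thm.CM} gives the following:

\begin{corollary}
\label{cor.recovery}
For all $1\leq r\leq n$ and $1\leq J\leq\ell$, there is an explicit list of at most $r^{1+1/J}nQ_n$ Pauli matrices which satisfies \eqref{eq.guarantee} with $C_0=1/\sqrt2$ and $C_1=10\sqrt J$.
\end{corollary}

The choice $J=\max\{1,\lceil\log_2r\rceil\}$ gives the list of size $rnQ_n$ announced in the introduction, while any fixed $J$ gives constants which are independent of $r$ and $n$.
When $r=n^{o(1)}$, the choice $J=1$ gives both absolute constants and $m=n^{1+o(1)}$.

These operators are far from being restricted isometries.
If $\varphi$ belongs to one of the $M$ bases, then $\|\Phi(\varphi\varphi^*)\|_2^2\geq n/M$ by \eqref{eq.norm}, whereas the average of $\|\Phi X\|_2^2$ over the $n^2$ matrix units is $1$.
Hence no rescaling of $\Phi$ satisfies even $(1,\delta)$-RIP unless $(1+\delta)/(1-\delta)\geq n/M$.
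The one-sided nature of RWP is therefore essential here.

The parameter $J$ counts the ranges into which we divide the singular values of a matrix.
Each range is handled by the following estimate, which we prove in Section~5:

\begin{proposition}
\label{prop.scale}
For every integer $1\leq k\leq n$ and every $\beta\in(0,1)$, there is an explicit list of at most $k\beta^{-2}Q_n$ Lagrangians whose sensing operator $\Phi$ satisfies
\[
|\langle X,A\rangle|
\leq\sqrt3\,\|A\|_2\|\Phi X\|_2+\beta\|A\|_\op\|X\|_*+\frac1{8\ell}\|A\|_2\|X\|_2
\]
for all $X,A\in\C^{n\times n}$ with $\rank(A)\leq k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Put $\kappa:=(4r)^{1/J}$, and for $1\leq j\leq J$, let $\Phi_j$ be given by Proposition~\ref{prop.scale} with
\[
k_j:=\min\{n,\lfloor\kappa^j\rfloor\},\qquad
\beta_j:=\frac1{8J}\sqrt{\frac{\kappa^{j-1}}r}\leq\frac14.
\]
The longest of these $J$ lists has length $M_0\leq64J^2r\kappa Q_n$.
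Repeat each list until its length lies in $[M_0,2M_0)$, and concatenate the results.
The final list has length at most $2JM_0\leq r^{1+1/J}Q_n$, and by \eqref{eq.norm}, its sensing operator satisfies
\begin{equation}
\label{eq.stack}
\|\Phi X\|_2^2\geq\frac1{2J}\sum_{j=1}^J\|\Phi_jX\|_2^2.
\end{equation}

Now pick $X$ with $\|X\|_2=1$ and $\|X\|_*<\sqrt r$.
Its singular values $s_1\geq s_2\geq\cdots$ satisfy both $s_i\leq1/\sqrt i$ and $s_i\leq\sqrt r/i$.
Let $A_j$ be the part of its singular value decomposition with indices $\kappa^{j-1}\leq i<\kappa^j$.
Then $\rank(A_j)\leq k_j$ and $\|A_j\|_\op\leq\kappa^{-(j-1)/2}$, and so
\[
\|A_j\|_2^2=\langle X,A_j\rangle
\leq\sqrt3\,\|A_j\|_2\|\Phi_jX\|_2+\frac1{8J}+\frac1{8\ell}.
\]
The singular values which we have left out satisfy $\sum_{i\geq4r}s_i^2\leq\frac{\sqrt r}{4r}\|X\|_*\leq\frac14$.
Summing over $j$ and applying Cauchy--Schwarz then gives
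\[
\frac34\leq\sum_{j=1}^J\|A_j\|_2^2
\leq\sqrt3\bigg(\sum_{j=1}^J\|\Phi_jX\|_2^2\bigg)^{1/2}+\frac14.
\]
Hence $\sum_j\|\Phi_jX\|_2^2\geq1/12$, and \eqref{eq.stack} gives $\|\Phi X\|_2^2\geq1/(24J)$.
\end{proof}

\section{Splitting every low-rank matrix evenly}

Suppose $\sigma$ is a \textit{density matrix}, that is, a positive semidefinite matrix of trace $1$, and suppose it has rank $k$.
There is room in $\C^n$ for $n/k$ conjugates of $\sigma$ with orthogonal ranges.
In this section, we construct a short list of isotropic subspaces $\Lambda$, each with almost $n/k$ elements, such that for every such $\sigma$, the conjugates $\{W_g\sigma W_g\}_{g\in\Lambda}$ are nearly orthogonal for most $\Lambda$ in the list.

We measure orthogonality with the von Neumann entropy $H(\sigma):=-\Tr[\sigma\ln\sigma]$.
The standard bounds on the entropy of a mixture (Section~11.3 of~\cite{NielsenC}) give $0\leq H(\T_\Lambda\sigma)-H(\sigma)\leq\ln|\Lambda|$, with equality on the right precisely when the conjugates have orthogonal ranges.

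\begin{definition}
The \textit{defect} of a subspace $\Lambda\subseteq\F_2^{2\ell}$ at a density matrix $\sigma$ is
\[
\delta_\sigma(\Lambda):=\ln|\Lambda|-H(\T_\Lambda\sigma)+H(\sigma)\geq0.
\]
\end{definition}

\begin{theorem}
\label{thm.balance}
For every integer $1\leq k\leq n$, there is an explicit list of at most $Q_n$ isotropic subspaces of a common dimension $b\geq0$ such that $K:=n/2^b$ satisfies $k\leq K\leq2^{18}\ell^6k$, and
\[
\E_\Lambda\,\delta_\sigma(\Lambda)\leq\frac1{(16\ell)^2}
\]
for every density matrix $\sigma$ of rank at most $k$.
\end{theorem}

We prove this with a series of lemmas, after collecting some tools.

\subsection{Entropy, bias and blocks}

Let $D(\sigma\|\tau):=\Tr[\sigma(\ln\sigma-\ln\tau)]$ denote the relative entropy of two density matrices.
It does not increase when a completely positive trace-preserving map, such as $\T_\Lambda$, is applied to both arguments~\cite{Lindblad}.
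We also use the well-known bounds
\begin{equation}
\label{eq.hellinger}
D(\sigma\|\tau)\geq-2\ln\Tr[\sigma^{1/2}\tau^{1/2}]\geq\|\sigma^{1/2}-\tau^{1/2}\|_2^2.
\end{equation}
To see these, write $\sigma=\sum_i\lambda_ix_ix_i^*$ and $\tau=\sum_j\mu_jy_jy_j^*$.
Then $D(\sigma\|\tau)$ is the mean of $-2\ln\sqrt{\mu_j/\lambda_i}$ under the probability weights $\lambda_i|x_i^*y_j|^2$, and so the first bound is Jensen's inequality.
The second follows from $-\ln u\geq1-u$.

The logarithm of $\T_\Lambda\sigma$, taken on its range, commutes with every $W_g$ with $g\in\Lambda$, and so it is fixed by the orthogonal projection $\T_\Lambda$.
It follows that
\begin{equation}
\label{eq.gain}
H(\T_\Lambda\sigma)-H(\sigma)=D(\sigma\|\T_\Lambda\sigma).
\end{equation}
Also, whenever $\Lambda\cap\Gamma=\{0\}$, the definition of the defect gives the chain rule
\begin{equation}
\label{eq.chain}
\delta_\sigma(\Lambda+\Gamma)=\delta_\sigma(\Lambda)+\delta_{\T_\Lambda\sigma}(\Gamma).
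\end{equation}
In particular, passing to a subspace cannot increase the defect.

A list $T$ in $\F_2^N$ is \textit{$\beta$-biased} if $|\E_{a\in T}(-1)^{f(a)}|\leq\beta$ for every nonzero linear functional $f$.
For $N\geq1$ and $\beta\in(0,1)$, we use the following list from~\cite{AlonGHP}, whose length is a power of two and is at most $(2N/\beta)^2$.
Let $q$ be the least power of two with $q\geq N/\beta$, and take the vectors $(\operatorname{tr}(x^iy))_{i=0}^{N-1}$ for $x,y\in\F_q$, where $\operatorname{tr}$ is the field trace.
The bias is at most $(N-1)/q$, since a nonzero polynomial of degree less than $N$ has fewer than $N$ roots.
When $N=0$, we take $T=\{0\}$.
All of the finite fields in this paper have characteristic $2$ and can be constructed deterministically in polynomial time~\cite{Shoup}.

Finally, let $\Lambda$ be isotropic with a fixed basis $g_1,\ldots,g_b$, and define
\[
P_v:=\prod_{i=1}^b\frac{I+(-1)^{v_i}W_{g_i}}2,\qquad v\in\F_2^b.
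\]
These orthogonal projections sum to $I$, and $\T_\Lambda X=\sum_vP_vXP_v$.
We call their ranges the \textit{blocks} of $\Lambda$; each has dimension $K=n/2^b$.
One may extend $g_1,\ldots,g_b$ to a symplectic basis by Gaussian elimination.
The corresponding Clifford unitary permutes the Pauli matrices up to sign and takes $W_{g_i}$ to $\sigma_z$ on the $i$th tensor factor.
In the resulting \textit{adapted coordinates}, we have $P_v=e_ve_v^*\otimes I_K$, and $\Lambda^\perp/\Lambda$ indexes the Pauli matrices on the last $\ell-b$ factors.

\subsection{One generator}

For $g\in\F_2^{2\ell}$, abbreviate $\T_gX:=\frac12(X+W_gXW_g)$.
Our first lemma says that a single generator from a small-bias list adds almost one full bit of entropy.

\begin{lemma}
\label{lem.one}
If $T$ is a $\beta$-biased list in $\F_2^{2\ell}$, then every density matrix $\tau$ satisfies
\[
\E_{g\in T}\,D(\tau\|\T_g\tau)\geq\ln2-\beta-\frac{\rank(\tau)}n.
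\]
\end{lemma}

\begin{proof}
Write $\tau^{1/2}=\sum_hc_hW_h/\sqrt n$.
The coefficients are real, with $\sum_hc_h^2=1$ and
\[
c_0^2=\frac{(\Tr[\tau^{1/2}])^2}n\leq\frac{\rank(\tau)}n.
\]
The matrix $(\T_g\tau)^{1/2}$ has unit Frobenius norm and is fixed by $\T_g$, and so its inner product with $\tau^{1/2}$ is at most $\|\T_g(\tau^{1/2})\|_2$.
Then \eqref{eq.hellinger} gives
\[
D(\tau\|\T_g\tau)
\geq-\ln\|\T_g(\tau^{1/2})\|_2^2
=-\ln\frac{1+\sum_h(-1)^{[g,h]}c_h^2}2
\geq\ln2-\sum_h(-1)^{[g,h]}c_h^2.
\]
The average of the last sum over $g\in T$ is at most $c_0^2+\beta$.
\end{proof}

\subsection{Many generators}

We need up to $\ell$ generators, and choosing them independently would produce more than $n$ subspaces.
Instead, we read all of them off overlapping parts of one short string.

\begin{lemma}
\label{lem.many}
For every integer $1\leq c\leq\ell$ and every $\beta\in(0,1)$, there is an explicit list of $2^{O(\log^2(4\ell/\beta))}$ isotropic subspaces of $\F_2^{2\ell}$ of dimension $c$ such that every density matrix $\sigma$ satisfies
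\[
\E_\Lambda\,\delta_\sigma(\Lambda)\leq2c\beta+\frac{16^c\rank(\sigma)}n.
\]
\end{lemma}

\begin{proof}
View our $\beta$-biased list as a map $T\colon\{0,1\}^t\to\F_2^{2\ell}$ with $2^t\leq(4\ell/\beta)^2$.
We first find $t$-element sets $S_1,\ldots,S_{2c}\subseteq\{1,\ldots,2t^2\}$ such that
\begin{equation}
\label{eq.design}
\sum_{j<i}2^{|S_i\cap S_j|}\leq2(i-1)\qquad\forall i.
\end{equation}
This is a weak design in the sense of~\cite{RazRV}, and we recall the construction.
Divide the ground set into $t$ groups of size $2t$, and let each set contain one element from each group.
If $S_i$ is chosen uniformly subject to this rule, then each term in \eqref{eq.design} has mean $(1+\frac1{2t})^t\leq2$.
We may therefore fix the elements of $S_i$ one at a time without increasing the conditional mean of the sum.

For each string $s\in\{0,1\}^{2t^2}$, put
\[
g_i:=T(s|_{S_i}),\qquad\Gamma_i:=\operatorname{span}\{g_1,\ldots,g_i\},\qquad\tau_i:=\T_{\Gamma_i}\sigma,
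\]
with $\tau_0=\sigma$.
Fix $i$, and fix the bits of $s$ outside of $S_i$.
As the remaining bits vary, each $g_j$ with $j<i$ takes at most $2^{|S_i\cap S_j|}$ values.
Let $\Gamma'$ be the span of all of these values, and put $\tau':=\T_{\Gamma'}\sigma$.
Then $\tau'$ does not depend on $s|_{S_i}$, and \eqref{eq.design} gives
\[
\rank(\tau')\leq|\Gamma'|\rank(\sigma)\leq4^{i-1}\rank(\sigma).
\]
Since $\Gamma_{i-1}\subseteq\Gamma'$, the map $\T_{\Gamma'}$ sends $\tau_{i-1}$ to $\tau'$ and sends $\T_{g_i}\tau_{i-1}$ to $\T_{g_i}\tau'$.
By \eqref{eq.gain} and the monotonicity of relative entropy, we then have
\[
H(\tau_i)-H(\tau_{i-1})=D(\tau_{i-1}\|\T_{g_i}\tau_{i-1})\geq D(\tau'\|\T_{g_i}\tau').
\]
We average the right-hand side over $s|_{S_i}$ using Lemma~\ref{lem.one}, then average over the other bits, and then sum over $i\leq2c$ to get
\[
\E_s\big[H(\tau_{2c})-H(\sigma)\big]\geq2c\ln2-2c\beta-\frac{16^c\rank(\sigma)}n.
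\]

Extend $\Gamma_{2c}$ to a subspace $\Gamma$ of dimension exactly $2c$.
Since $H(\T_\Gamma\sigma)\geq H(\tau_{2c})$, the average of $\delta_\sigma(\Gamma)$ obeys the claimed bound.
Finally, $\Gamma$ contains an isotropic subspace $\Lambda$ of dimension $c$, which can be found greedily.
Indeed, the symplectic complement in $\Gamma$ of an isotropic subspace of dimension $d<c$ has dimension at least $2c-d>d$, and so it contains a new vector.
By \eqref{eq.chain}, $\delta_\sigma(\Lambda)\leq\delta_\sigma(\Gamma)$.
Our list consists of one such $\Lambda$ for each $s$.
\end{proof}

Lemma~\ref{lem.many} supplies a constant fraction of the $\log_2(n/k)$ generators we want.
To obtain the rest, we apply it again inside the blocks, where the dimension has dropped and the rank has not grown.

\begin{proof}[Proof of Theorem~\ref{thm.balance}]
Put $\eta:=1/(512\ell^3)$, and start from the list whose only member is $\{0\}$.
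Suppose the current list consists of isotropic subspaces of dimension $b$, and put $K:=n/2^b$ and $\Delta:=\log_2(K/k)$.
If $K/k<\eta^{-2}=2^{18}\ell^6$, we stop.
Otherwise $\Delta\geq18$, and we apply Lemma~\ref{lem.many} on $\ell-b$ qubits with
\[
c:=\lfloor\Delta/8\rfloor,\qquad\beta:=\eta/\ell.
\]
The new list consists of all sums $\Lambda+\Gamma$, where $\Lambda$ is in the current list, and $\Gamma$ comes from the lemma and acts on the last $\ell-b$ factors in coordinates adapted to $\Lambda$.
These sums are isotropic of dimension $b+c$.

Pick $\sigma$ of rank at most $k$.
In coordinates adapted to $\Lambda$, we have $\T_\Lambda\sigma=\sum_vp_v\,e_ve_v^*\otimes\sigma_v$ for a probability vector $(p_v)$ and $K\times K$ density matrices $\sigma_v$.
Each $p_v\sigma_v$ is a compression of $\sigma$, and so we may take $\rank(\sigma_v)\leq k$.
The entropy of this block diagonal matrix is $-\sum_vp_v\ln p_v+\sum_vp_vH(\sigma_v)$, and $\T_\Gamma$ acts on each $\sigma_v$ separately.
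Hence \eqref{eq.chain} and Lemma~\ref{lem.many} give
\[
\E_\Gamma\,\delta_\sigma(\Lambda+\Gamma)-\delta_\sigma(\Lambda)
=\sum_vp_v\,\E_\Gamma\,\delta_{\sigma_v}(\Gamma)
\leq2c\beta+2^{4c-\Delta}
\leq\eta+2^{-\Delta/2}\leq2\eta.
\]
There are at most $\ell$ rounds, and so the final average defect is at most $2\eta\ell=(16\ell)^{-2}$.

Each round replaces $\Delta$ by $\Delta-c\in[\frac78\Delta,\frac{15}{16}\Delta]$.
Thus $K\geq k$ throughout, and the number of rounds is in fact $O(\log\ell)$.
Since each round multiplies the length of the list by $2^{O(\log^2\ell)}$, the final length is at most $Q_n$.
A member of the final list is computed from its $O(\log\ell)$ strings by linear algebra over $\F_2$, and so the list is explicit.
\end{proof}

\section{From small defect to robust width}

In this section, we prove Proposition~\ref{prop.scale}.
We move $A$ slightly so that it is split exactly evenly by the blocks of $\Lambda$, we approximate the result in operator norm using few block diagonals, and we measure those block diagonals in stabilizer bases.
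Each step has its own lemma.
Throughout, $\Lambda$ is isotropic with basis $g_1,\ldots,g_b$, projections $P_v$ and block dimension $K=n/2^b$.

\begin{lemma}
\label{lem.round}
Let $U\in\C^{n\times d}$ have orthonormal columns with $d\leq K$, let $\Sigma$ be a positive diagonal $d\times d$ matrix with $\|\Sigma\|_2=1$, and put $\sigma:=U\Sigma^2U^*$.
Then there exists $\tilde U\in\C^{n\times d}$ such that
\[
\tilde U^*P_v\tilde U=2^{-b}I\quad\forall v\in\F_2^b,
\qquad
\|(U-\tilde U)\Sigma\|_2^2\leq\delta_\sigma(\Lambda).
\]
\end{lemma}

\begin{proof}
Put $G_v:=\Sigma U^*P_vU\Sigma$, so that $\sum_vG_v=\Sigma^2$.
Since $d\leq K$, there is a polar decomposition $P_vU\Sigma=O_vG_v^{1/2}$ in which $O_v$ is an isometry from $\C^d$ into the range of $P_v$.
Then $\tilde U:=2^{-b/2}\sum_vO_v$ has the first property.
For the second, \eqref{eq.hellinger} gives
\[
\|(U-\tilde U)\Sigma\|_2^2
=\sum_v\|G_v^{1/2}-2^{-b/2}\Sigma\|_2^2
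\leq D\Big(\bigoplus_vG_v\,\Big\|\,\bigoplus_v2^{-b}\Sigma^2\Big)
=b\ln2+H(\Sigma^2)-H\Big(\bigoplus_vG_v\Big).
\]
The right-hand side equals $\delta_\sigma(\Lambda)$, since $\Sigma^2$ has the same nonzero eigenvalues as $\sigma$, and $G_v$ has the same nonzero eigenvalues as $P_v\sigma P_v$.
\end{proof}

For $a\in\F_2^b$, define the \textit{$a$th block diagonal} of $X$ by
\[
\Pi_aX:=\sum_vP_{v+a}XP_v.
\]
Call $([h,g_i])_{i=1}^b$ the \textit{syndrome} of $h\in\F_2^{2\ell}$.
If $h$ has syndrome $a$, then $W_hP_v=P_{v+a}W_h$.
Hence $\Pi_a$ is the orthogonal projection onto the span of the Pauli matrices with syndrome $a$.

\begin{lemma}
\label{lem.sample}
Suppose $U,V\in\C^{n\times d}$ satisfy $\|P_vU\|_\op,\|P_vV\|_\op\leq2^{-b/2}$ for every $v$.
Pick $\Sigma\in\C^{d\times d}$ and a $\beta$-biased list $T$ in $\F_2^b$, and put
\[
Z:=U\Sigma V^*,\qquad Y:=2^b\,\E_{a\in T}\,\Pi_aZ.
\]
Then $\|Y-Z\|_\op\leq\beta\|\Sigma\|_\op$.
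\end{lemma}

\begin{proof}
We have $Y-Z=\sum_{v,w}E_{vw}P_vZP_w$, where $E_{vw}:=2^b\operatorname{Pr}_{a\in T}(a=v+w)-1$.
The matrix $E$ is diagonalized by the characters of $\F_2^b$.
The trivial character has eigenvalue $0$, and any other character $\chi$ has eigenvalue $2^b\,\E_a\chi(a)$, so $\|E\|_\op\leq2^b\beta$.
For unit vectors $x,y\in\C^n$, we then have
\begin{align*}
|x^*(Y-Z)y|
&=\bigg|\sum_{v,w}E_{vw}(U^*P_vx)^*\Sigma(V^*P_wy)\bigg|\\
&\leq\|E\otimes\Sigma\|_\op\bigg(\sum_v\|U^*P_vx\|_2^2\bigg)^{1/2}\bigg(\sum_w\|V^*P_wy\|_2^2\bigg)^{1/2}.
\end{align*}
Since $\|U^*P_vx\|_2^2\leq2^{-b}\|P_vx\|_2^2$, and similarly for $V$, each of the last two sums is at most $2^{-b}$.
\end{proof}

The third lemma is the usual construction of mutually unbiased bases~\cite{WoottersF}, carried out in every block.

\begin{lemma}
\label{lem.spread}
If $K\geq2$, then there is an explicit list $\mathcal S(\Lambda)$ of $K+1$ Lagrangians, each containing $\Lambda$, whose union is $\Lambda^\perp$.
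Every vector in the corresponding stabilizer bases lies in a block of $\Lambda$, and every matrix $B$ with $B=P_vBP_v$ for some $v$ satisfies
\begin{equation}
\label{eq.mub}
\sum_{L\in\mathcal S(\Lambda)}\sum_{\varphi\in\B(L)}|\varphi^*B\varphi|^2=\|B\|_2^2+|\Tr B|^2.
\end{equation}
\end{lemma}

\begin{proof}
Identify the symplectic space $\Lambda^\perp/\Lambda$ with $\F_K^2$ under the form $\operatorname{tr}(xy'+x'y)$, and take the preimages of the $K+1$ lines through the origin.
These are Lagrangians containing $\Lambda$, and so their stabilizer bases refine the blocks.
In adapted coordinates, $B$ is a $K\times K$ matrix.
Each nonidentity Pauli matrix on $\C^K$ belongs to exactly one line, while the identity belongs to all $K+1$.
By Parseval's identity, the left-hand side of \eqref{eq.mub} is then $\|B\|_2^2+K\cdot|\Tr B|^2/K$.
\end{proof}

When $b\geq1$ and $a\neq0$, let $\Lambda_a:=\{\sum_ic_ig_i:c\cdot a=0\}$, and let $\Lambda_0$ be any fixed subspace of index two in $\Lambda$.
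Every $h$ with syndrome $a$ lies in $\Lambda_a^\perp$, and so the $2K+1$ Lagrangians in $\mathcal S(\Lambda_a)$ cover all such $h$.
When $b=0$, the $K+1$ Lagrangians in $\mathcal S(\Lambda)$ cover everything.
In either case, we pad with repetitions to get a list $\mathcal C(\Lambda,a)$ of exactly $3K$ Lagrangians.
Since $2^bK=n$, this list satisfies
\begin{equation}
\label{eq.cover}
2^b\|\Pi_aX\|_2^2\leq3n\,\E_{L\in\mathcal C(\Lambda,a)}\|\T_LX\|_2^2\qquad\forall X\in\C^{n\times n}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop.scale}]
Let $\Lambda$ range over the list in Theorem~\ref{thm.balance}, let $a$ range over our $\beta$-biased list $T$ in $\F_2^b$, and concatenate the lists $\mathcal C(\Lambda,a)$.
The total length is at most $Q_n\cdot(2\ell/\beta)^2\cdot3K$, which has the claimed form since $K\leq2^{18}\ell^6k$.

We may assume $\|A\|_2=1$.
Write the compact singular value decomposition $A=U\Sigma V^*$.
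For each $\Lambda$, let $\tilde U$ and $\tilde V$ be given by Lemma~\ref{lem.round}, and put
\[
Z_\Lambda:=\tilde U\Sigma\tilde V^*,\qquad Y_\Lambda:=2^b\,\E_{a\in T}\,\Pi_aZ_\Lambda.
\]
Then
\begin{equation}
\label{eq.three}
|\langle X,A\rangle|
\leq\E_\Lambda|\langle X,Y_\Lambda\rangle|
+\|X\|_*\,\E_\Lambda\|Y_\Lambda-Z_\Lambda\|_\op
+\|X\|_2\,\E_\Lambda\|Z_\Lambda-A\|_2.
\end{equation}

For the first term, note that $2^{b/2}P_v\tilde U$ and $2^{b/2}P_w\tilde V$ are isometries.
Thus $\|P_vZ_\Lambda P_w\|_2=2^{-b}$ for all $v$ and $w$, and so $\|\Pi_aZ_\Lambda\|_2=2^{-b/2}$.
Since $\Pi_a$ is an orthogonal projection, Cauchy--Schwarz, \eqref{eq.cover} and \eqref{eq.norm} give
\[
\E_\Lambda|\langle X,Y_\Lambda\rangle|
\leq\E_\Lambda\E_a\,2^{b/2}\|\Pi_aX\|_2
\leq\Big(\E_\Lambda\E_a\,2^b\|\Pi_aX\|_2^2\Big)^{1/2}
\leq\sqrt3\,\|\Phi X\|_2.
\]
For the second term, Lemma~\ref{lem.sample} gives $\|Y_\Lambda-Z_\Lambda\|_\op\leq\beta\|A\|_\op$.
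For the third, $V$ and $\tilde U$ are isometries, and so
\[
\|Z_\Lambda-A\|_2
\leq\|(U-\tilde U)\Sigma\|_2+\|(V-\tilde V)\Sigma\|_2
\leq\sqrt{\delta_{AA^*}(\Lambda)}+\sqrt{\delta_{A^*A}(\Lambda)}.
\]
By Theorem~\ref{thm.balance} and Jensen's inequality, the average of the right-hand side is at most $1/(8\ell)$.
Substituting these three bounds into \eqref{eq.three} proves the proposition, and with it Theorem~\ref{thm.main}.
\end{proof}

\section{Applications}

\subsection{Tomography with fixed settings}

Measuring one copy of a state $\sigma$ in the basis $\B(L)$ returns $\varphi\in\B(L)$ with probability $\varphi^*\sigma\varphi$.
Suppose $N$ copies are divided equally among $M$ bases, and let $f_{L,\varphi}$ denote the observed relative frequencies.
Let $\hat\sigma$ minimize $\E_L\sum_\varphi(\varphi^*\tau\varphi-f_{L,\varphi})^2$ over all density matrices $\tau$.
As observed in~\cite{KalevKD}, positivity takes the place of nuclear norm minimization here.

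\begin{corollary}
\label{cor.tomography}
For every $1\leq r\leq n$, there is an explicit list of $M\leq rQ_n$ stabilizer bases such that, for every density matrix $\sigma$ and every positive multiple $N$ of $M$, the expected value of $\|\hat\sigma-\sigma\|_*$ over the measurement outcomes is at most
\[
4\|\sigma-\sigma_r\|_*+\sqrt{\frac{r^2nQ_n}N}.
\]
\end{corollary}

A dimension count shows that on the order of $r$ bases are necessary.
Moreover, any nonadaptive scheme which measures one copy at a time needs on the order of $r^2n$ copies to reach a small constant error~\cite{HaahEtal}.
Our scheme meets both lower bounds up to the factor $Q_n$.

\begin{proof}
Apply Theorem~\ref{thm.main} with $16r$ in place of $r$ and with $J=\ell$.
Put $X:=\hat\sigma-\sigma$ and
\[
\epsilon^2:=n\,\E_L\sum_{\varphi\in\B(L)}(\varphi^*\sigma\varphi-f_{L,\varphi})^2.
\]
Each basis receives $N/M$ copies, and so $\epsilon^2$ has expected value at most $nM/N$.
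By \eqref{eq.norm} and the optimality of $\hat\sigma$, we have $\|\Phi X\|_2\leq2\epsilon$.

Since $\Tr X=0$, the norm $\|X\|_*$ is twice the sum of the positive eigenvalues of $-X$.
The largest $r$ of these sum to at most $\sqrt r\|X\|_2$.
Since $-X\preceq\sigma$, the others are bounded by the corresponding eigenvalues of $\sigma$.
Hence
\[
\|X\|_*\leq2\sqrt r\,\|X\|_2+2\|\sigma-\sigma_r\|_*.
\]
By RWP, either $\|X\|_2\leq\|X\|_*/(4\sqrt r)$ or $\|X\|_2\leq10\sqrt\ell\,\epsilon$.
In both cases, $\|X\|_*\leq4\|\sigma-\sigma_r\|_*+20\sqrt{r\ell}\,\epsilon$, and taking expected values gives the result.
\end{proof}

\subsection{Phase retrieval}

When $X^\natural=xx^*$, the numbers $\varphi^*X^\natural\varphi=|\varphi^*x|^2$ are intensity measurements of a vector $x$, and reconstruction by semidefinite programming is known as PhaseLift~\cite{CandesSV}.
For Gaussian measurement vectors, Cand\`es and Li~\cite{CandesL} bound the error by the $\ell_1$ norm of the noise.
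We obtain a bound of this type for explicit bases.
Given a list of $M$ Lagrangians, define
\[
\Psi X:=\frac1M\big(\varphi^*X\varphi\big)_{L,\ \varphi\in\B(L)},
\qquad
Fx:=\frac1{\sqrt M}\big(\varphi^*x\big)_{L,\ \varphi\in\B(L)}.
\]
Then $|\Tr X|\leq\|\Psi X\|_1\leq\|X\|_*$, and $F$ is an isometry.

\begin{theorem}
\label{thm.l1}
For every $\theta\in(0,1)$, there is an explicit list of at most $\theta^{-2}Q_n$ Lagrangians such that
\[
\|X\|_\op\leq\theta\|X\|_*+550\,\|\Psi X\|_1\qquad\forall X\in\C^{n\times n}.
\]
\end{theorem}

This statement uses only the case $k=1$ of Theorem~\ref{thm.balance}.
It is the part of our work which is closest to the identification codes of~\cite{FawziHS}, from which a similar statement for other measurements could presumably be derived.

\begin{proof}
Let $\Lambda$ range over the list in Theorem~\ref{thm.balance} with $k=1$; that construction has $K\geq2$.
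Let $L$ range over $\mathcal S(\Lambda)$, and let $a$ range over our $\beta$-biased list in $\F_2^\ell$, where $\beta:=\theta/128$.
As in Section~5, let $L_a$ denote the corresponding subspace of index two in $L$.
We concatenate the three-element lists $\mathcal S(L_a)$, for a total length of at most $Q_n(K+1)(2\ell/\beta)^2\cdot3$, which has the claimed form.

Pick a unit vector $x$.
For each $\Lambda$, Lemma~\ref{lem.round} gives a unit vector $\tilde x$ with $\|P_v\tilde x\|_2^2=2^{-b}$ for every $v$, and $\E_\Lambda\|x-\tilde x\|_2\leq1/16$.
Applying \eqref{eq.mub} to each $P_v\tilde x\tilde x^*P_v$ and summing over $v$ gives
\[
\E_{L\in\mathcal S(\Lambda)}\sum_{\varphi\in\B(L)}|\varphi^*\tilde x|^4=\frac{2\cdot2^{-b}}{K+1}\leq\frac2n.
\]
Obtain $x'$ from $\tilde x$ by deleting every coordinate in the basis $\B(L)$ of modulus larger than $8/\sqrt n$.
Then $\|x'\|_2\leq1$ and $\E_L\|\tilde x-x'\|_2^2\leq\frac n{64}\cdot\frac2n$, and so
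\[
\E_{\Lambda,L}\|x-x'\|_2\leq\frac1{16}+\frac{\sqrt2}8\leq\frac14.
\]
Now choose unit vectors $x$ and $y$ with $x^*Xy=\|X\|_\op$, and form $x'$ and $y'$ in this way.
Since $|x^*Xy-x'^*Xy'|\leq\|X\|_\op(\|x-x'\|_2+\|y-y'\|_2)$, we get
\begin{equation}
\label{eq.flat}
\|X\|_\op\leq2\,\E_{\Lambda,L}|x'^*Xy'|.
\end{equation}

The blocks of $L$ are spanned by the individual vectors of $\B(L)=\{\varphi_w\}_{w\in\F_2^\ell}$, and Lemma~\ref{lem.sample} applies to $x'/8$ and $y'/8$ with $L$ in place of $\Lambda$.
Every entry of $x'y'^*$ in this basis has modulus at most $64/n$, and so
\begin{equation}
\label{eq.entries}
|x'^*Xy'|\leq64\beta\|X\|_*+64\,\E_a\sum_w|\varphi_{w+a}^*X\varphi_w|.
\end{equation}
Each block of $L_a$ is spanned by two vectors of $\B(L)$, and $\varphi_w$ and $\varphi_{w+a}$ always lie in the same block.
The compression $B$ of $X$ to such a block therefore accounts for two terms of the last sum, which total at most $\sqrt2\|B\|_2$.
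By \eqref{eq.mub}, $\|B\|_2$ is at most the sum of $|\varphi^*X\varphi|$ over the six vectors from the bases of $\mathcal S(L_a)$ which lie in this block.
Summing over the blocks and averaging gives
\[
\E_{\Lambda,L,a}\sum_w|\varphi_{w+a}^*X\varphi_w|\leq3\sqrt2\,\|\Psi X\|_1.
\]
Combining this with \eqref{eq.flat} and \eqref{eq.entries} proves the result, since $384\sqrt2<550$.
\end{proof}

\begin{corollary}
\label{cor.phase}
There is an absolute constant $C_2$ and an explicit list of at most $Q_n$ stabilizer bases with the following properties:
\begin{itemize}
\item[(a)]
For every $x\in\C^n$ and every noise vector $e$, any minimizer $X^\star$ of $\|\Psi X-(\Psi(xx^*)+e)\|_1$ over $X\succeq0$ satisfies $\|X^\star-xx^*\|_*\leq C_2\|e\|_1$.
\item[(b)]
For all $x,y\in\C^n$, with absolute values taken entrywise,
\[
\frac1{C_2}\min_{|\omega|=1}\|x-\omega y\|_2\leq\big\||Fx|-|Fy|\big\|_2\leq\min_{|\omega|=1}\|x-\omega y\|_2.
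\]
\end{itemize}
\end{corollary}

Part (b) is the worst-case stability studied in~\cite{BandeiraCMN}.
Both parts extend to dimensions which are not powers of two by padding $x$ with zeros.

\begin{proof}
Apply Theorem~\ref{thm.l1} with $\theta=1/4$.
If $Z\succeq0$, then $X:=Z-xx^*$ has at most one negative eigenvalue, and so
\[
\|X\|_*\leq\Tr X+2\|X\|_\op\leq\tfrac12\|X\|_*+1101\,\|\Psi X\|_1.
\]
Thus $\|X\|_*\leq2202\,\|\Psi X\|_1$.
For (a), take $Z=X^\star$, in which case $\|\Psi X\|_1\leq2\|e\|_1$.

For (b), the upper bound holds because $F$ is an isometry.
For the lower bound, we may assume $y^*x\geq0$.
Then
\[
\|yy^*-xx^*\|_*=\|x-y\|_2\|x+y\|_2\geq\|x-y\|_2\cdot\frac{\|x\|_2+\|y\|_2}{\sqrt2},
\]
while Cauchy--Schwarz gives $\|\Psi(yy^*-xx^*)\|_1\leq\big\||Fx|-|Fy|\big\|_2(\|x\|_2+\|y\|_2)$.
Taking $Z=yy^*$ completes the proof with $C_2=4404$.
\end{proof}

\section{Discussion}

This paper shows that randomness can be removed from compressed sensing with Pauli measurements at a cost of $n^{o(1)}$ in the number of observables.
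The construction is a union of few orthonormal bases, and as we saw in Section~3, no such union is a restricted isometry.
It is the characterization in~\cite{CahillM} which makes these operators admissible.

Our results are asymptotic, and we have not tried to make the constants practical.
They also fall short of the random constructions in two respects.
First, $Q_n$ is quasipolynomial in the number of qubits, whereas random lists lose only a polynomial factor.
This loss comes entirely from the length of the list in Theorem~\ref{thm.balance}, which uses $O(\log\ell)$ rounds of $O(\log^2\ell)$ bits each.
Every other step costs a fixed power of $\ell$.
Second, we use separate measurements for each range of singular values, which is the source of the trade-off between $r^{1/J}$ and $\sqrt J$.
The following problem asks to remove both losses:

\begin{problem}
Is there an explicit list of $rn\operatorname{polylog}(n)$ Pauli matrices whose sensing operator satisfies $(1/\sqrt r,\alpha)$-RWP for an absolute constant $\alpha>0$?
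\end{problem}

An explicit list of length $\operatorname{poly}(\ell)$ in Theorem~\ref{thm.balance} would achieve this number of observables with $\alpha$ of order $1/\sqrt{\log2r}$.
It would also be interesting to treat the time-frequency shifts over a cyclic group of prime order, where the chains of subgroups used in Section~4 are not available.

\begin{thebibliography}{99}
\small

\bibitem{AlexeevBFM}
B.\ Alexeev, A.\ S.\ Bandeira, M.\ Fickus, D.\ G.\ Mixon, Phase retrieval with polarization, SIAM J.\ Imaging Sci.\ 7 (2014) 35--66.

\bibitem{AlonGHP}
N.\ Alon, O.\ Goldreich, J.\ H{\aa}stad, R.\ Peralta, Simple constructions of almost $k$-wise independent random variables, Random Structures Algorithms 3 (1992) 289--304.

\bibitem{AmbainisS}
A.\ Ambainis, A.\ Smith, Small pseudo-random families of matrices: Derandomizing approximate quantum encryption, RANDOM 2004.

\bibitem{BandeiraCMN}
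A.\ S.\ Bandeira, J.\ Cahill, D.\ G.\ Mixon, A.\ A.\ Nelson, Saving phase: Injectivity and stability for phase retrieval, Appl.\ Comput.\ Harmon.\ Anal.\ 37 (2014) 106--125.

\bibitem{BandeiraCM}
A.\ S.\ Bandeira, Y.\ Chen, D.\ G.\ Mixon, Phase retrieval from power spectra of masked signals, Inf.\ Inference 3 (2014) 83--102.

\bibitem{BertaFW}
M.\ Berta, O.\ Fawzi, S.\ Wehner, Quantum to classical randomness extractors, arXiv:1111.2026.

\bibitem{BhojanapalliJ}
S.\ Bhojanapalli, P.\ Jain, Universal matrix completion, ICML 2014.

\bibitem{BourgainEtal}
J.\ Bourgain, S.\ Dilworth, K.\ Ford, S.\ Konyagin, D.\ Kutzarova, Explicit constructions of RIP matrices and related problems, Duke Math.\ J.\ 159 (2011) 145--185.

\bibitem{CahillM}
J.\ Cahill, D.\ G.\ Mixon, Robust width: A characterization of uniformly stable and robust compressed sensing, arXiv:1408.4409.

\bibitem{CandesL}
E.\ J.\ Cand\`es, X.\ Li, Solving quadratic equations via PhaseLift when there are about as many equations as unknowns, Found.\ Comput.\ Math.\ 14 (2014) 1017--1026.

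\bibitem{CandesSV}
E.\ J.\ Cand\`es, T.\ Strohmer, V.\ Voroninski, PhaseLift: Exact and stable signal recovery from magnitude measurements via convex programming, Comm.\ Pure Appl.\ Math.\ 66 (2013) 1241--1274.

\bibitem{CheraghchiI}
M.\ Cheraghchi, P.\ Indyk, Nearly optimal deterministic algorithm for sparse Walsh--Hadamard transform, SODA 2016.

\bibitem{DePVR}
A.\ De, C.\ Portmann, T.\ Vidick, R.\ Renner, Trevisan's extractor in the presence of quantum side information, arXiv:0912.5514.

\bibitem{FawziHS}
O.\ Fawzi, P.\ Hayden, P.\ Sen, From low-distortion norm embeddings to explicit uncertainty relations and efficient information locking, J.\ ACM 60 (2013), Article 44.

\bibitem{FlammiaGLE}
S.\ T.\ Flammia, D.\ Gross, Y.-K.\ Liu, J.\ Eisert, Quantum tomography via compressed sensing: Error bounds, sample complexity, and efficient estimators, arXiv:1205.2300.

\bibitem{ForbesS}
M.\ A.\ Forbes, A.\ Shpilka, On identity testing of tensors, low-rank recovery and compressed sensing, arXiv:1111.0663.

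\bibitem{GrossKK}
D.\ Gross, F.\ Krahmer, R.\ Kueng, A partial derandomization of PhaseLift using spherical designs, J.\ Fourier Anal.\ Appl.\ 21 (2015) 229--266.

\bibitem{GrossEtal}
D.\ Gross, Y.-K.\ Liu, S.\ T.\ Flammia, S.\ Becker, J.\ Eisert, Quantum state tomography via compressed sensing, Phys.\ Rev.\ Lett.\ 105 (2010) 150401.

\bibitem{HaahEtal}
J.\ Haah, A.\ W.\ Harrow, Z.\ Ji, X.\ Wu, N.\ Yu, Sample-optimal tomography of quantum states, IEEE Trans.\ Inform.\ Theory 63 (2017) 5628--5641.

\bibitem{HeimanSS}
E.\ Heiman, G.\ Schechtman, A.\ Shraibman, Deterministic algorithms for matrix completion, Random Structures Algorithms 45 (2014) 306--317.

\bibitem{Indyk}
P.\ Indyk, Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$, STOC 2007.

\bibitem{KalevKD}
A.\ Kalev, R.\ L.\ Kosut, I.\ H.\ Deutsch, Quantum tomography protocols with positivity are compressed sensing protocols, arXiv:1502.00536.

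\bibitem{Kech}
M.\ Kech, Explicit frames for deterministic phase retrieval via PhaseLift, arXiv:1508.00522.

\bibitem{KuengRT}
R.\ Kueng, H.\ Rauhut, U.\ Terstiege, Low rank matrix recovery from rank one measurements, Appl.\ Comput.\ Harmon.\ Anal.\ 42 (2017) 88--116.

\bibitem{KuengZG}
R.\ Kueng, H.\ Zhu, D.\ Gross, Low rank matrix recovery from Clifford orbits, arXiv:1610.08070.

\bibitem{KummerleM}
C.\ K\"ummerle, D.\ G.\ Mixon, Explicit restricted isometries with $k=m^{2/3-o(1)}$, arXiv:2611.14475.

\bibitem{Lindblad}
G.\ Lindblad, Completely positive maps and entropy inequalities, Comm.\ Math.\ Phys.\ 40 (1975) 147--151.

\bibitem{Liu}
Y.-K.\ Liu, Universal low-rank matrix recovery from Pauli measurements, arXiv:1103.2816.

\bibitem{NielsenC}
M.\ A.\ Nielsen, I.\ L.\ Chuang, Quantum Computation and Quantum Information, Cambridge University Press, 2000.

\bibitem{NisanW}
N.\ Nisan, A.\ Wigderson, Hardness vs randomness, J.\ Comput.\ System Sci.\ 49 (1994) 149--167.

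\bibitem{QinWZ}
Z.\ Qin, M.\ B.\ Wakin, Z.\ Zhu, Statistical and algorithmic foundations of probing quantum systems with compressive measurements: A review, arXiv:2605.27191.

\bibitem{RazRV}
R.\ Raz, O.\ Reingold, S.\ Vadhan, Extracting all the randomness and reducing the error in Trevisan's extractors, J.\ Comput.\ System Sci.\ 65 (2002) 97--128.

\bibitem{RechtFP}
B.\ Recht, M.\ Fazel, P.\ A.\ Parrilo, Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization, SIAM Rev.\ 52 (2010) 471--501.

\bibitem{Shoup}
V.\ Shoup, New algorithms for finding irreducible polynomials over finite fields, Math.\ Comp.\ 54 (1990) 435--447.

\bibitem{Trevisan}
L.\ Trevisan, Extractors and pseudorandom generators, J.\ ACM 48 (2001) 860--879.

\bibitem{WoottersF}
W.\ K.\ Wootters, B.\ D.\ Fields, Optimal state-determination by mutually unbiased measurements, Ann.\ Physics 191 (1989) 363--381.

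\end{thebibliography}

\end{document}
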